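\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\RRT}{{\RR^2\times\TT}}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\vect}{\mathfrak t}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\sech}{sech}

\newtheorem{lem}{Lemma}[section]
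\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{remark}[lem]{Remark}
\setlist[enumerate]{label={(\alph*)}}
\numberwithin{equation}{section}

\title{The Cauchy problem for helical vortex measures\\ in 3D Navier--Stokes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the 3D incompressible Navier--Stokes equations are globally well posed for every helical, uniformly locally integrable initial velocity whose vorticity is a uniformly locally finite measure. No restriction is placed on size, sign, swirl, singular part or decay at infinity. Uniqueness holds among helical solutions that are bounded for positive times and keep these two local norms bounded as $t\to0$; closeness to a Lamb--Oseen vortex is not assumed. For finite measures we obtain the helical counterpart of the two-dimensional theorem of Gallagher and Gallay, including convergence to the Lamb--Oseen vortex for large times. Earlier results covered one helix, with conditional uniqueness, and integrable vorticities. The short-time argument needs no symmetry. For arbitrary circulation, it also gives local solutions for $C^1$ filaments and global solutions for Lipschitz graphs of small slope.
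\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The subject of this paper is the evolution of a viscous fluid whose initial vorticity is a measure with helical symmetry. With the viscosity normalized to one, the velocity solves
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\pa_tu+u\cdot\na u-\Delta u+\na p=0,\qquad t>0,\ x\in\RR^3,\\
&\dv u=0,\\
&u(0)=u_0,
\end{aligned}\right.
\end{equation}
and the vorticity $\w=\curl u$ solves
\begin{equation}\label{NSw}
\pa_t\w-\Delta\w=\curl(u\times\w).
\end{equation}
The basic example is a vortex filament with circulation $\alpha\in\RR$ along an oriented curve $\Gamma$,
\begin{equation}\label{filament}
\w_0=\alpha\delta_\Gamma,\qquad \langle\delta_\Gamma,\varphi\rangle=\int_\Gamma\varphi\cdot d\vec s .
\end{equation}
Its velocity behaves like the inverse of the distance to $\Gamma$. It is therefore not locally square integrable, and its critical norms do not become small when one zooms in.

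In two dimensions the problem with measure data is completely understood. Global solutions exist for every finite measure \cite{Cot,GMO}. Uniqueness was proved for a small atomic part in \cite{GMO}, for one Dirac mass in \cite{GW}, and in general by Gallagher and Gallay \cite{GG}. Their only assumptions are regularity for $t>0$ and a bound on $\norm{\w(t)}_{L^1}$.

In three dimensions, small data in a Morrey space of measures were treated in \cite{GM}. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} constructed local solutions for \eqref{filament} with any $\alpha$ and any smooth closed embedded curve. These are unique among solutions close to a Lamb--Oseen vortex near $\Gamma$. Further uniqueness criteria for the straight filament are given in \cite{BG}. For axisymmetric flows without swirl, a circular filament generates a unique global solution \cite{FS,GSv}.

Helical flows have vortex stretching, yet they are globally regular when the energy is finite \cite{MTL}. The two results closest to ours are due to Gancedo and Hidalgo-Torn\'e. In \cite{GH1} they constructed a global smooth solution when $\Gamma$ is a helix, with short-time uniqueness under the closeness condition of \cite{BGH}. In \cite{GH2} they proved global well-posedness for helical $\w_0\in L^1(\RRT)$, in a class of solutions whose Kato norm tends to zero as $t\to0$. A filament does not belong to that class. For large times, Vila \cite{Vila} showed that the Lamb--Oseen vortex attracts its helical $H^1$ perturbations.

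Here we solve the problem for all helical measures of finite mass per period, with the uniqueness class of \cite{GG}. This covers vortex sheets, countable families of filaments of either sign, and their sums. More generally, we only need velocity and vorticity to have bounded mass on unit balls.

\subsection{General notation}

We write $A\lesssim B$ for $A\le CB$. Points are $x=(\widetilde x,x_3)$, with $r=|\widetilde x|$, and $B(x,l)$ is an open ball in $\RR^3$. We put $\TT=\RR/2\pi\mathbb Z$ and identify objects on $\RRT$ with periodic ones on $\RR^3$. For a function or a measure, $\norm{f}_{\uloc}=\sup_x\int_{B(x,1)}|f|$.

The kernel of $e^{t\Delta}\mathbb P\dv$ is denoted by $\KK_t$, where $\mathbb P$ is the Leray projector and $\dv(a\otimes b)=\sum_i\pa_i(a_ib)$. The Duhamel term and the Biot--Savart law are
\[
\BB[a,b](t)=\int_0^t\KK_{t-s}*(a\otimes b)(s)\,ds,\qquad \BS[\mu]=\int_0^\infty\curl e^{s\Delta}\mu\,ds .
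\]
For $y\in\RR^2$ we set
\[
G(y)=\frac1{4\pi}e^{-|y|^2/4},\qquad v^G(y)=\frac{y^\perp}{2\pi|y|^2}\big(1-e^{-|y|^2/4}\big).
\]
The Lamb--Oseen vortex is $U^G(t,x)=t^{-1/2}(v^G(\widetilde x/\sqrt t),0)$.

\subsection{Statement of results and outline of the proof}

We begin with the short-time theory, which involves no symmetry.

\begin{defi}
A regular solution on $(0,T]$ is a continuous divergence-free field $u$, bounded on $[s,T]\times\RR^3$ for every $s>0$, such that
\begin{equation}\label{mild}
u(t)=e^{(t-s)\Delta}u(s)-\int_s^t\KK_{t-\tau}*(u\otimes u)(\tau)\,d\tau,\qquad 0<s<t\le T.
\end{equation}
\end{defi}

\begin{defi}
For $0<\rho\le\infty$, with suprema over $x\in\RR^3$ and finite $l\in(0,\rho]$, let
\[
\norm{\mu}_{\MM_\rho}=\sup_{x,l}\frac{|\mu|(B(x,l))}{l},\qquad
[f]_\rho=\sup_{x,l}\frac1{l^2}\int_{B(x,l)}|f|+\norm{\curl f}_{\MM_\rho}.
\]
For finite $T\le\rho^2$, $X(K,\rho,T)$ is the set of regular solutions on $(0,T]$ with
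\[
t^{1/2}\norm{u(t)}_{L^\infty}+[u(t)]_\rho\le K,\qquad 0<t\le T.
\]
\end{defi}

Regular solutions are smooth. Each element of $X(K,\rho,T)$ has a limit in $L^1_\loc$ as $t\to0$ (Lemma \ref{lem:compact}), which we call its datum. The next quantity measures how far a field is from being two-dimensional at scale $\sqrt t$.

\begin{defi}
For a $C^1$ field $f$ with bounded gradient, let
\[
\sigma_x(f,t)=\min_{|\vect|=1}\ \sup_{y\in\RR^3}\ t\,e^{-|x-y|/\sqrt t}\,|\vect\cdot\na f(y)|,\qquad \sigma(f,t)=\sup_x\sigma_x(f,t).
\]
\end{defi}

\begin{theo}[Uniqueness]\label{theo:unique}
For every $K$ there is $\eps(K)>0$ with the following property. If $u,v\in X(K,\rho,T)$ have the same datum, and $\sigma(u(t),t)\le\eps(K)$ and $\sigma(v(t),t)\le\eps(K)$ for $0<t\le T$, then $u=v$.
\end{theo}

\begin{theo}[Local-in-time existence]\label{theo:local}
For every $M\ge1$ there are $K,\delta>0$ with the following property. Let $0<\rho\le\infty$ and let $u_0$ be divergence free, with
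\[
[u_0]_\rho\le M,\qquad \sigma(e^{t\Delta}u_0,t)\le\delta\quad\text{for }0<t\le\rho^2.
\]
Then there is a solution with datum $u_0$ that belongs to $X(K,\rho,T)$ for all finite $T\le\delta\rho^2$ and satisfies $\sigma(u(t),t)\le\eps(K)$. Moreover:
\begin{enumerate}
\item If $\sigma(e^{t\Delta}u_0,t)\to0$ as $t\to0$, then $\sigma(u(t),t)\to0$.
\item If $u_0$ is periodic in $x_3$, so is $u$, and the mass of $|\w(t)|$ over one period is at most $C(M)$ times that of $|\w_0|$.
\end{enumerate}
\end{theo}

The next corollary lowers the regularity of the curve in the local existence theorems of \cite{BGH,GH1}.

\begin{coro}[Rough filaments]\label{coro:rough}
Let $u_0=\BS[\w_0]$.
\begin{enumerate}
\item Let $\w_0=\sum_{j=1}^J\alpha_j\delta_{\Gamma_j}$, with $\alpha_j\in\RR$ and $\Gamma_j$ disjoint closed embedded $C^1$ curves in $\RR^3$ or in $\RRT$. Then some class $X(K,\rho,T)$ contains a solution with datum $u_0$ and $\sigma(u(t),t)\to0$ as $t\to0$. Any two such solutions agree where both are defined.
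\item For every $\alpha\in\RR$ there is $\kappa>0$ such that \eqref{filament} generates a global smooth solution whenever $\Gamma$ is the graph of a $\kappa$-Lipschitz map $x_3\mapsto\widetilde x$. If $\Gamma$ consists of two half-lines from the origin, this solution is self-similar.
\end{enumerate}
\end{coro}

The difficulty in Theorem \ref{theo:unique} is that the difference $w$ of two solutions satisfies a linear equation with large critical coefficients. We normalize $w$ in the norm $\sup_t t^{1/2}\norm{w(t)}_{L^\infty}$ and zoom in where this norm is almost attained. The limit is a nonzero solution, with zero datum, of the equation linearized at a two-dimensional flow. We then cut off its frequencies in the invariant direction and zoom in again. This leads to the two-dimensional linearization at a Lamb--Oseen vortex, where no such solution exists. A third rescaling argument gives the a priori bounds for Theorem \ref{theo:local}. We never decompose the measure or straighten a curve.

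Combining rescaling with a Liouville theorem is a classical strategy; see \cite{KNSS}, and \cite{GG,BG} for compactness arguments as $t\to0$. The Gaussian energy estimate at the end of Proposition \ref{prop:oseen} is due to Gallay and Wayne \cite{GW}.

We turn to helical flows. Scaling and reflection allow us to fix the pitch and the orientation.

\begin{defi}
Let $R_\theta$ be the rotation of angle $\theta$ about the $x_3$ axis, and $S_\theta x=R_\theta x+\theta e_3$. A scalar $g$ is helical if $g\circ S_\theta=g$ for all $\theta$. A vector field or vector measure $f$ is helical if $f\circ S_\theta=R_\theta f$ for all $\theta$, in the sense of distributions. We put
\[
\norm{f}_\VV=\norm{f}_\uloc+\norm{\curl f}_\uloc .
\]
\end{defi}

\begin{theo}[Global-in-time well-posedness for helical measures]\label{theo:main}
Let $u_0$ be helical and divergence free, with $\curl u_0$ a measure and $\norm{u_0}_\VV\le M<\infty$.
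\begin{enumerate}
\item There is a helical regular solution $u$ on $(0,\infty)$ with $u(t)\to u_0$ in $L^1_\loc$ as $t\to0$. For every $T<\infty$,
\[
\sup_{0<t\le T}\big(\norm{u(t)}_\VV+t^{1/2}\norm{u(t)}_{L^\infty}\big)\le C(M,T).
\]
\item Let $v$ be a helical regular solution on $(0,T]$. If along some sequence $t_n\to0$ the fields $v(t_n)$ are bounded in $\VV$ and tend to $u_0$ in distributions, then $v=u$.
\item If helical divergence-free data are bounded in $\VV$ and tend to $u_0$ in distributions, their solutions tend to $u$ in $C^\infty_\loc((0,\infty)\times\RR^3)$.
\end{enumerate}
\end{theo}

\begin{theo}[Finite measures]\label{theo:finite}
Let $\w_0$ be a helical divergence-free finite measure on $\RRT$. Then \eqref{NSw}, with $u=\BS[\w]$, has a unique helical solution
\[
\w\in C((0,\infty);L^1\cap L^\infty(\RRT)),\qquad \sup_{t>0}\norm{\w(t)}_{L^1}<\infty,
\]
such that $\w(t)\rightharpoonup\w_0$ weakly-$*$ as $t\to0$. Uniqueness also holds on every interval $(0,T)$. With $\alpha=\frac1{2\pi}\int_\RRT e_3\cdot d\w_0$,
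\[
\lim_{t\to\infty}\Big\|\w(t)-\frac\alpha tG\Big(\frac{\widetilde x}{\sqrt t}\Big)e_3\Big\|_{L^1(\RRT)}=0 .
\]
\end{theo}

Here \eqref{NSw} is understood in Duhamel form between positive times. Helical fields satisfy the hypotheses on $\sigma$ automatically, so the lifespan depends only on $\norm{u_0}_\VV$. To control this norm for all times we use a weighted energy estimate. It needs no decay, because the $x_3$-average of a helical flow has no radial component.

\begin{remark}
By Theorem \ref{theo:unique}, the solution of Theorem \ref{theo:main} is also the only one in the classes $X(K,\rho,T)$ with $\sigma(u(t),t)\to0$, whether helical or not. We do not prove that the condition on $\sigma$ can be dropped for solutions without symmetry. To our knowledge this is open even for the straight filament; see \cite{BG}. Our constants come from compactness arguments and are not explicit.
\end{remark}

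Section \ref{sec:scheme} sets up the rescaling. Theorem \ref{theo:unique} is proved in Section \ref{sec:unique}, Theorem \ref{theo:local} and its corollary in Section \ref{sec:local}, and the helical theorems in Section \ref{sec:global}.

\section{Construction of the rescaling scheme}\label{sec:scheme}

The rescaling at a point $x_0$ is $u^{x_0,\lambda}(t,x)=\lambda u(\lambda^2t,x_0+\lambda x)$. It maps $X(K,\rho,T)$ onto $X(K,\rho/\lambda,T/\lambda^2)$, and
\[
\sigma_0(u^{x_0,\lambda}(t),t)=\sigma_{x_0}(u(\lambda^2t),\lambda^2t).
\]
The classes $X$ and the quantity $\sigma$ are also invariant under rigid motions.

\subsection{Bounded solutions}

Let $k_t(x)=(\sqrt t+|x|)^{-4}$, so that $\norm{k_t}_{L^1}\lesssim t^{-1/2}$. It is classical that $|\KK_t|\lesssim k_t$, and that the derivatives of order $j\ge0$ of the heat kernel are bounded by $C_jt^{(1-j)/2}k_t$. Covering space by balls of radius $\sqrt t$, we get for any measure $m\ge0$ and any $L\ge0$
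\begin{equation}\label{cover}
\int_{|x-y|\ge L\sqrt t}k_t(x-y)\,dm(y)\lesssim\frac{1}{(1+L)\,t^{2}}\sup_zm(B(z,\sqrt t)).
\end{equation}
In particular,
\begin{equation}\label{heat}
\norm{\na^je^{t\Delta}f}_{L^\infty}\le C_jt^{-(1+j)/2}[f]_\rho,\qquad t\le\rho^2.
\end{equation}

We use the standard theory for bounded data, from \cite{GIM} and \cite[Section 4]{KNSS}.

\begin{lem}\label{lem:bounded}
Let $u_0$ be bounded and divergence free. The equation $u=e^{t\Delta}u_0-\BB[u,u]$ has at most one bounded solution on any time interval. It has one for $t\le c\norm{u_0}_{L^\infty}^{-2}$, and there
\[
t^{i+j/2}\norm{\pa_t^i\na^ju(t)}_{L^\infty}\le C_{i,j}\norm{u_0}_{L^\infty}.
\]
This solution satisfies \eqref{NS} with $p(t)\in BMO$. If all derivatives of $u_0$ are bounded, those of $u$ are bounded up to $t=0$.
\end{lem}

We call the data in the last sentence smooth data, and their solutions classical. Restarting shortly before time $t$, we see that a regular solution with $|u|\le Kt^{-1/2}$ satisfies
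\begin{equation}\label{smooth}
|\pa_t^i\na^ju|\le C(K,i,j)\,t^{-i-(1+j)/2}.
\end{equation}

Given $a,b\in X(K,\rho,T)$, we shall study the linear problem
\begin{equation}\label{linear}
w=-\BB[a,w]-\BB[w,b],\qquad \sup_{0<t\le T}t^{1/2}\norm{w(t)}_{L^\infty}<\infty.
\end{equation}
The integrals converge absolutely. Indeed, if $|w|\le t^{-1/2}$ and $\tau\le t/2$, then \eqref{cover} gives
\begin{equation}\label{early}
\int_0^\tau k_{t-s}*(|a||w|)(s)\,ds\lesssim t^{-2}\int_0^\tau Kt\,s^{-1/2}ds\lesssim K\tau^{1/2}t^{-1},
\end{equation}
and likewise for $b$. For $t\ge s>0$, $w$ is a bounded mild solution of a linear Stokes system with smooth bounded coefficients. The iteration behind Lemma \ref{lem:bounded} then gives two facts. If $|w|\le t^{-1/2}$, then $w$ satisfies \eqref{smooth}. If $w(s)=0$, then $w(t)=0$ for $t\ge s$. We refer to the second one as forward uniqueness.

\subsection{Compactness}

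\begin{lem}\label{lem:compact}
\begin{enumerate}
\item Each $u\in X(K,\rho,T)$ tends in $L^1_\loc$ as $t\to0$ to a field $u_0$ with $[u_0]_\rho\le K$, and $u=e^{t\Delta}u_0-\BB[u,u]$.
\item Let $u_n\in X(K,\rho_n,T)$, where either $\rho_n\equiv\rho$ or $\rho_n\to\rho=\infty$. A subsequence converges in $C^\infty_\loc((0,T]\times\RR^3)$ to some $u\in X(K,\rho,T)$, and the data converge in $L^1_\loc$ to the datum of $u$.
\item Let $a_n\to a$ and $b_n\to b$ as in (b). If $w_n$ solves \eqref{linear} with coefficients $a_n,b_n$ and $|w_n|\le t^{-1/2}$, a subsequence converges in $C^\infty_\loc$ to a solution with coefficients $a,b$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:morrey}(b), the fields $u(s)$ form a relatively compact set in $L^1_\loc$. Let $u_0$ be a limit point as $s\to0$. We pass to the limit in \eqref{mild}, using \eqref{cover} for the tail of the heat term and \eqref{early} for the other term. The resulting formula determines $e^{t\Delta}u_0$, so the limit point is unique. This proves (a).

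In (b) and (c), compactness follows from \eqref{smooth} and Lemma \ref{lem:morrey}(b), and the bounds are lower semicontinuous. In the Duhamel integrals, the part over $(0,\tau)$ is uniformly small by \eqref{early}. The part over $(\tau,t)$ converges by dominated convergence.
\end{proof}

Three properties of $\sigma$ follow directly from its definition.
\begin{enumerate}[label=($\sigma$\arabic*)]
\item $\sigma_x(f,t)$ is nondecreasing in $t$.
\item If $f_n\to f$ in $C^1_\loc$ with $\norm{\na f_n}_{L^\infty}$ bounded, then $\sigma_x(f_n,t)\to\sigma_x(f,t)$.
\item $\sigma_x(f,t)=0$ if and only if $\vect\cdot\na f\equiv0$ for some unit vector $\vect$.
\end{enumerate}
By \eqref{heat}, \eqref{cover} and \eqref{smooth}, property ($\sigma$2) applies to the solutions in Lemma \ref{lem:compact}(b) and to the heat flows of their data.

\subsection{Planar solutions}

We say that $U$ is planar if $U\in X(K,\infty,1)$ for some $K$ and $\vect\cdot\na U\equiv0$ for some fixed unit vector $\vect$.

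If $U\in X(K,\infty,1)$ and $\sigma(U(t),t)=0$ for all $t$, then $U$ is planar. To see this, consider the sets $\{|\vect|=1:\vect\cdot\na U(t)\equiv0\}$. They are compact, nonempty by ($\sigma$3), and increasing in $t$ by Lemma \ref{lem:bounded}. So they have a common element.

We need the following two-dimensional result. It is contained in \cite[Theorem 1.1 and Sections 2.1, 3]{GG}, and the Gaussian bound comes from \cite{Osada,CL}.

\begin{theo}\label{theo:GG}
Let $\nu$ be a finite measure on $\RR^2$. The two-dimensional vorticity equation has at most one solution $\zeta\in C((0,T);L^1\cap L^\infty)$ that is bounded in $L^1$ and tends weakly-$*$ to $\nu$ as $t\to0$. If $V$ is its velocity, the fundamental solution $\Phi$ of $\pa_t+V\cdot\na-\Delta$ satisfies
\[
0<\Phi(t,x;s,y)\le\frac{C}{t-s}\exp\Big(-\frac{|x-y|^2}{8(t-s)}\Big),\qquad 0\le s<t<T,
\]
where $C$ depends only on an upper bound for $|\nu|(\RR^2)$. Moreover $\zeta(t,x)=\int\Phi(t,x;0,y)\,d\nu(y)$.
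\end{theo}

\begin{lem}\label{lem:planar}
\begin{enumerate}
\item Let $U$ be planar, with datum $U_0$, $[U_0]_\infty\le M$ and $\mu=\curl U_0$. There is $C_0=C_0(M)$, independent of $K$, such that
\[
|U(1,0)|\le\frac{C_0}{R}\big(1+|\mu|(B(0,R))\big)\qquad\text{for all }R>0.
\]
\item Two planar solutions with the same datum coincide.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume $\pa_3U=0$. Then $\mu=\nu\otimes dx_3$ for a vector measure $\nu$ on $\RR^2$, and $2|\nu|(\RR^2)=\norm{\mu}_{\MM_\infty}\le M$. In the same way, $\curl U(t)$ is bounded in $L^1(\RR^2)$.

Write $U=(V,U_3)$ and $\zeta=\pa_1V_2-\pa_2V_1$. By Lemma \ref{lem:morrey}(c), $V$ is the two-dimensional Biot--Savart velocity of $\zeta$, and
\[
|U_0(y)|\lesssim\int_{\RR^2}\frac{d|\nu|(z)}{|y-z|},\qquad y\in\RR^2.
\]
Both $\zeta$ and $U_3$ solve $\pa_tf+V\cdot\na f=\Delta f$. Duhamel's formula gives $\zeta\in C((0,1];L^1\cap L^\infty)$, so Theorem \ref{theo:GG} applies with initial measure $\nu_3$. We also represent $U_3(t)$ through $\Phi$ in terms of $U_3(s)$ and let $s\to0$. This is allowed because $U_3(s)$ is bounded in $L^1_\uloc$ and converges in $L^1_\loc$. We obtain
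\begin{equation}\label{gauss}
\begin{aligned}
|\zeta(t,x)|&\le\frac Ct\int e^{-|x-y|^2/8t}\,d|\nu|(y),\\
|U_3(t,x)|&\le\frac Ct\int e^{-|x-y|^2/8t}\,|U_{0,3}(y)|\,dy.
\end{aligned}
\end{equation}
The convolution of $e^{-|y|^2/8}$ and $|y|^{-1}$ is bounded by a multiple of $(1+|y|)^{-1}$. Hence
\[
|U(1,0)|\le C\int\frac{d|\nu|(z)}{1+|z|}\le C|\nu|(\{|z|<R/2\})+\frac{CM}{R}.
\]
It remains to note that $R\,|\nu|(\{|z|<R/2\})\le|\mu|(B(0,R))$.

(b) Suppose that the two solutions are invariant in the same direction. Then their parts $V$ agree by Theorem \ref{theo:GG}. The difference of the third components obeys \eqref{gauss} with zero datum, so it vanishes.

Otherwise $\mu$ is invariant under a plane of translations. Since $\norm{\mu}_{\MM_\infty}<\infty$, this forces $\mu=0$. Then $U_0=0$, and both solutions vanish by \eqref{gauss}.
\end{proof}

\section{The linearized equation, uniqueness}\label{sec:unique}

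\subsection{Linearization at the Lamb--Oseen vortex}

\begin{prop}\label{prop:oseen}
Let $\alpha\in\RR$, and let $w$ solve \eqref{linear} on $(0,1]$ with $a=b=\alpha U^G$. If $\pa_3w=0$, then $w=0$.
\end{prop}

\begin{proof}
In this proof space variables belong to $\RR^2$, and constants depend on $\alpha$ and $w$.

\emph{Step 1: algebraic decay.} Integrating $k_t$ in the third variable gives
\[
|w(t,x)|\lesssim\int_0^t\int_{\RR^2}\frac{|w(s,y)|\,dy\,ds}{(\sqrt{t-s}+|x-y|)^3(\sqrt s+|y|)}.
\]
Consider the bound
\begin{equation}\label{decay}
|w(t,x)|\lesssim t^{(\gamma-1)/2}(\sqrt t+|x|)^{-\gamma}.
\end{equation}
We claim that if it holds for some $\gamma\in[0,2]\setminus\{1\}$, then it holds for $\gamma+1$. By scaling it is enough to check this for $t=1$ and $|x|\ge2$. The region $|y|\ge|x|/2$ contributes at most
\[
C|x|^{-1-\gamma}\int_0^1(1-s)^{-1/2}s^{(\gamma-1)/2}ds\lesssim|x|^{-1-\gamma}.
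\]
The other region contributes at most
\[
C|x|^{-3}\int_0^1s^{(\gamma-1)/2}\int_{|y|<|x|}\frac{dy\,ds}{(\sqrt s+|y|)^{1+\gamma}}\lesssim
\begin{cases}|x|^{-2-\gamma},&\gamma<1,\\ |x|^{-3},&\gamma>1.\end{cases}
\]
This proves the claim. Now \eqref{decay} holds for $\gamma=0$, hence for $\gamma=1$ and so for $\gamma=1/2$. Two more steps give $\gamma=5/2$.

In particular $\norm{w_3(t)}_{L^1(\RR^2)}\lesssim t^{1/2}$. Since $\pa_tw_3+\alpha U^G\cdot\na w_3=\Delta w_3$, this norm is nonincreasing. Thus $w_3=0$.

\emph{Step 2: Gaussian decay.} Write $(w_1,w_2)=t^{-1/2}v(\tau,y)$, with $\tau=\log t\le0$ and $y=x/\sqrt t$. The vorticity $z=\pa_1v_2-\pa_2v_1$ solves
\begin{equation}\label{selfsim}
\pa_\tau z+\alpha v^G\cdot\na z+\alpha v\cdot\na G=\LL z,\qquad \LL=\Delta+\tfrac12y\cdot\na+1.
\end{equation}
Uniformly in $\tau$, we have $|v|\lesssim(1+|y|)^{-5/2}$, and all derivatives of $v$ are bounded by \eqref{smooth}. Interpolation on unit discs gives $|z|\lesssim(1+|y|)^{-9/4}$. The decay of $v$ also shows that $\int z\,dy=0$ and that $v$ is the Biot--Savart velocity of $z$.

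Let $g=e^{-|y|^2/5}$ and $q=|y|^{-9/4}$. Both are radial, so $v^G\cdot\na$ annihilates them. For $|y|\ge9$,
\[
\LL g=\Big(\frac15-\frac{|y|^2}{25}\Big)g\le-g,\qquad \LL q=\Big(\frac{81}{16|y|^2}-\frac18\Big)q\le-\frac q{16}.
\]
Moreover $|\alpha v\cdot\na G|\lesssim g$. The maximum principle on $\{|y|\ge9\}$ therefore gives, for $\tau_0\le\tau\le0$,
\[
|z(\tau,y)|\le Cg(y)+Ce^{-(\tau-\tau_0)/16}q(y),
\]
with $C$ independent of $\tau_0$. Letting $\tau_0\to-\infty$, we find $|z|\lesssim g$ everywhere. By interpolation again, each derivative of $z$ is $O(e^{-|y|^2/6})$.

\emph{Step 3: energy estimate.} By Step 2, $E(\tau)=\int G^{-1}z^2dy$ is bounded on $(-\infty,0]$. Multiply \eqref{selfsim} by $G^{-1}z$ and integrate. The first transport term vanishes because $G^{-1}v^G$ is divergence free. The second one is a multiple of
\[
\int z\,y\cdot v\,dy=\frac1{2\pi}\iint\frac{y\cdot(y-y')^\perp}{|y-y'|^2}z(y)z(y')\,dy\,dy',
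\]
which vanishes by antisymmetry. Since $\LL z=\dv(G\na(z/G))$ and $\int z\,dy=0$, the Gaussian Poincar\'e inequality gives
\[
E'=-2\int G\,|\na(z/G)|^2dy\le-E.
\]
Thus $E(\tau)\le e^{\tau_0-\tau}E(\tau_0)\to0$ as $\tau_0\to-\infty$. Hence $z=0$ and $v=0$.
\end{proof}

\subsection{Linearization at a planar solution}

\begin{lem}\label{lem:zoom}
Let $a_n,b_n\in X(K,\rho_n,T_n)$ have the same datum, with $T_n/\rho_n^2\to0$. Let $w_n\not\equiv0$ solve \eqref{linear} with these coefficients, and put $A_n=\sup_{t\le T_n}t^{1/2}\norm{w_n(t)}_{L^\infty}$. There are $x_n\in\RR^3$ and $\lambda_n\in(0,\sqrt{T_n}]$ such that, along a subsequence,
\[
a_n^{x_n,\lambda_n}\to a_*,\qquad b_n^{x_n,\lambda_n}\to b_*,\qquad A_n^{-1}w_n^{x_n,\lambda_n}\to w_*
\]
as in Lemma \ref{lem:compact}. Here $a_*,b_*\in X(K,\infty,1)$ have the same datum, and $w_*$ is a nonzero solution of \eqref{linear} with these coefficients.
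\end{lem}

\begin{proof}
Choose $(t_n,x_n)$ with $t_n^{1/2}|w_n(t_n,x_n)|\ge A_n/2$, and let $\lambda_n=t_n^{1/2}$. Then $\rho_n/\lambda_n\to\infty$, so Lemma \ref{lem:compact} applies. The limit satisfies $|w_*(1,0)|\ge1/2$.
\end{proof}

\begin{prop}\label{prop:liouville}
Let $U$ be planar. Every solution of \eqref{linear} with $a=b=U$ vanishes.
\end{prop}

\begin{proof}
We may assume $\pa_3U=0$. Suppose that $w\not\equiv0$ is a solution. Convolution in $x_3$ with a Schwartz function preserves \eqref{linear}. Using an approximate identity with compactly supported Fourier transform, we may assume that the $x_3$-frequencies of $w$ are bounded. Bernstein's inequality then gives
\begin{equation}\label{bernstein}
\norm{\pa_3w(t)}_{L^\infty}\le\Lambda\norm{w(t)}_{L^\infty}
\end{equation}
for some constant $\Lambda$.

By forward uniqueness, $w\not\equiv0$ on each interval $(0,1/n]$. Apply Lemma \ref{lem:zoom} with $a_n=b_n=U$, $w_n=w$ and $T_n=1/n$. The limit $U_*=a_*=b_*$ is independent of $x_3$. So is $w_*$, because the rescaling replaces $\Lambda$ in \eqref{bernstein} by $\lambda_n\Lambda\to0$.

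We now identify $U_*$. The initial vorticity of $U$ is $\nu\otimes dx_3$, with $\nu$ finite. The rescaled one is $\nu_n\otimes dx_3$, where $\nu_n(E)=\nu(\widetilde x_n+\lambda_nE)$. Along a subsequence, $\widetilde x_n\to z\in\RR^2\cup\{\infty\}$. For every $R$,
\[
|\nu|\big(\{y\ne z:|y-\widetilde x_n|<R\lambda_n\}\big)\to0.
\]
Thus only a possible atom at $z$ survives, and the limit of $\nu_n$ is $c\,\delta_{y_0}$ for some $c\in\RR^3$ and $y_0\in\RR^2$. The limiting vorticity is divergence free, so $c=\alpha e_3$. By Lemmas \ref{lem:morrey}(c) and \ref{lem:planar}(b), $U_*$ is a translate of $\alpha U^G$. Proposition \ref{prop:oseen} gives $w_*=0$, a contradiction.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{theo:unique}]
Suppose the statement fails for some $K$. Then there are $u_n\ne v_n$ in $X(K,\rho_n,T_n)$, with the same datum, for which both quantities $\sigma$ are at most $1/n$. The difference $w_n=u_n-v_n$ solves \eqref{linear} with $a=u_n$ and $b=v_n$. By forward uniqueness it does not vanish on any initial interval. We can therefore decrease $T_n$ so that $T_n/\rho_n^2\to0$, and apply Lemma \ref{lem:zoom}.

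By ($\sigma$2), $\sigma$ vanishes on $a_*$ and $b_*$, so both are planar. They coincide by Lemma \ref{lem:planar}(b). Proposition \ref{prop:liouville} gives $w_*=0$, a contradiction.
\end{proof}

\section{A priori estimates, short time existence}\label{sec:local}

Fix $M\ge1$. Let $N$ denote the norm of $\MM_1$ or, for fields that are periodic in $x_3$ with any period, the mass over one period. In both cases $N$ is monotone and $N(k*F)\le\norm{k}_{L^1(\RR^3)}N(F)$. So there is an absolute constant $C_*$ with
\[
N(\curl e^{t\Delta}F)\le C_*t^{-1/2}N(F).
\]
With $C_0(M)$ from Lemma \ref{lem:planar}, we set
\[
\eta=\frac1{2\pi C_*},\qquad R=\frac{2C_0(M)}\eta .
\]

\subsection{A pointwise estimate}

The next lemma says that the velocity can be large only near points where the initial vorticity is concentrated. It is essential that the constants in \eqref{pointwise} do not depend on $K$.

\begin{lem}\label{lem:pointwise}
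For every $K$ and $\eps'>0$ there is $\delta_1=\delta_1(M,K,\eps')\in(0,1)$ with the following property. Let $u\in X(K,\rho,T)$, with $T\le\delta_1\rho^2$ and $[u_0]_\rho\le M$. Assume that
\[
\sigma(e^{t\Delta}u_0,t)\le\delta_1,\qquad \sigma(u(t),t)\le\eps(K),\qquad 0<t\le T.
\]
Then, for $0<t\le T$ and all $x$, we have $\sigma_x(u(t),t)\le\eps'$ and
\begin{equation}\label{pointwise}
t^{1/2}|u(t,x)|\le\eta+\frac\eta2\,t^{-1/2}\,|\w_0|\big(B(x,R\sqrt t)\big).
\end{equation}
\end{lem}

\begin{proof}
Otherwise there are solutions $u_n$ that satisfy the hypotheses with $\delta_1=1/n$, and points $(t_n,x_n)$ where one of the conclusions fails. After rescaling we may assume $(t_n,x_n)=(1,0)$, and then $\rho_n\to\infty$. By Lemma \ref{lem:compact} and ($\sigma$2), a subsequence converges to some $U\in X(K,\infty,1)$ with
\[
[U_0]_\infty\le M,\qquad \sigma(U(t),t)\le\eps(K),\qquad \sigma(e^\Delta U_0,1)=0.
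\]
Since $e^\Delta$ is injective on tempered distributions, $\vect\cdot\na U_0=0$ for some unit vector $\vect$. For $h\in\RR$, the solutions $U$ and $U(\cdot,\cdot+h\vect)$ have the same datum, so they coincide by Theorem \ref{theo:unique}. Thus $U$ is planar.

By ($\sigma$2), $\sigma_0(u_n(1),1)\to0$. Hence it is \eqref{pointwise} that fails for large $n$. The mass of an open ball is lower semicontinuous, so
\[
|U(1,0)|\ge\eta+\frac\eta2\,|\curl U_0|(B(0,R)).
\]
This contradicts Lemma \ref{lem:planar}(a), because $C_0/R=\eta/2$.
\end{proof}

\subsection{Estimates for smooth data}

\begin{prop}\label{prop:apriori}
There are $K$, $C_3$ and $\delta\le1/2$, depending only on $M$, with the following property. Let $u_0$ be a smooth datum with $[u_0]_1\le M$ and $\sigma(e^{t\Delta}u_0,t)\le\delta$ for $0<t\le\delta$. Then the classical solution exists on $[0,\delta]$, belongs to $X(K,1,\delta)$, and satisfies
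\[
\sigma(u(t),t)\le\eps(K),\qquad N(\w(t))\le C_3N(\w_0).
\]
\end{prop}

\begin{proof}
The constant $K\ge2$ is chosen below. Let $\delta$ be the minimum of $\delta_1(M,K,\eps(K)/2)$, $R^{-2}$ and $K^{-4}$. Suppose that for some $T\le\delta$ within the lifespan,
\begin{equation}\label{boot}
t^{1/2}\norm{u(t)}_{L^\infty}+[u(t)]_1\le K,\qquad \sigma(u(t),t)\le\eps(K),\qquad 0<t\le T.
\end{equation}
We show that both bounds improve by a factor of two. For the second one this is Lemma \ref{lem:pointwise}.

Since $R\sqrt t\le1$, estimate \eqref{pointwise} gives
\[
t^{1/2}\norm{u(t)}_{L^\infty}\le K_1:=\eta+C_0M.
\]
Hence $|\w|\le C(M)/t$ by \eqref{smooth}. Multiplying \eqref{pointwise} by $t^{-1/2}|\w|$, we get
\[
|u||\w|\le\eta\,t^{-1/2}|\w|+C(M)\,t^{-2}\,\mathbf 1_{B(0,R\sqrt t)}*|\w_0|.
\]
Therefore
\[
N(u\times\w)\le t^{-1/2}\big(\eta N(\w)+C_2N(\w_0)\big),\qquad C_2=C_2(M).
\]
Let $S=\sup_{t\le T}N(\w(t))$. If $N(\w_0)$ is finite, so is $S$, because \eqref{NSw} is a linear equation for $\w$ with bounded coefficient $u$. Duhamel's formula for \eqref{NSw} and the identity $\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$ give
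\[
S\le N(\w_0)+\pi C_*\big(\eta S+C_2N(\w_0)\big).
\]
As $\pi C_*\eta=1/2$, we obtain $S\le C_3N(\w_0)$ with $C_3=C_3(M)$.

Next, \eqref{cover} and \eqref{boot} give
\[
\norm{e^\Delta u(t)}_{L^\infty}\lesssim M+\int_0^t\norm{|u(s)|^2}_\uloc\,ds\lesssim M+K^2t^{1/2}\le M+1.
\]
By Lemma \ref{lem:morrey}(a), $[u(t)]_1\le K_2$ for some $K_2\ge M$ that depends only on $M$. Choosing $K=2(K_1+K_2)$ yields the improvement.

Both quantities in \eqref{boot} are continuous in $t$, because $u$ is continuous with values in $W^{1,\infty}$. At $t=0$ they equal $[u_0]_1\le K/2$ and $0$. So \eqref{boot} holds up to time $\delta$ as long as the solution exists, and Lemma \ref{lem:bounded} excludes blow-up before that time.
\end{proof}

\subsection{Short time existence}

\begin{proof}[Proof of Theorem \ref{theo:local}]
If $\rho<\infty$, we rescale to $\rho=1$. For $n\ge2$, the fields $u_0^n=e^{\Delta/n}u_0$ are smooth data with $[u_0^n]_1\le M$. By ($\sigma$1),
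\[
\sigma(e^{t\Delta}u_0^n,t)\le\sigma\big(e^{(t+1/n)\Delta}u_0,t+1/n\big)\le\delta,\qquad t\le\delta.
\]
Proposition \ref{prop:apriori} and Lemma \ref{lem:compact} give a solution $u\in X(K,1,\delta)$ with datum $u_0$. The bound on $\sigma$ passes to the limit by ($\sigma$2), and (b) follows from Fatou's lemma. For (a), apply Lemma \ref{lem:pointwise} with arbitrary $\eps'$ on a short enough interval.

If $\rho=\infty$, we use the result for every finite $\rho$. The solutions so obtained extend each other by Theorem \ref{theo:unique}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:rough}]
In both cases $\w_0$ is divergence free and $\norm{\w_0}_{\MM_\infty}<\infty$. By Lemma \ref{lem:morrey}(c), $[u_0]_\infty\le M$ for some $M\ge1$. In (b), $M$ depends only on $\alpha$ if $\kappa\le1$.

We use the following observation. Let $f_n$ be divergence free with $[f_n]_\infty\le M$, and suppose that $\curl f_n$ converges to a measure that is invariant in some direction. By Lemma \ref{lem:morrey}, the limit of $f_n$ has the same invariance. Hence $\sigma_0(e^\Delta f_n,1)\to0$ by ($\sigma$2).

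In (a), the curves are locally $C^1$ graphs with uniformly continuous tangent. Any sequence of rescalings of $\w_0$ with $\lambda_n\to0$ therefore has a subsequence that converges to zero or to a straight filament. The observation gives $\sigma(e^{t\Delta}u_0,t)\to0$ as $t\to0$. Theorem \ref{theo:local} applies with $\rho$ small. Uniqueness follows from Theorem \ref{theo:unique} and forward uniqueness.

In (b), rescalings of $\kappa$-Lipschitz graphs are again such graphs. If $\kappa_n\to0$, the corresponding filaments converge along a subsequence to zero or to a vertical filament. Hence $\sup_{t>0}\sigma(e^{t\Delta}u_0,t)\le\delta$ when $\kappa$ is small enough, and Theorem \ref{theo:local} applies with $\rho=\infty$. If $\Gamma$ is invariant under dilations, then $u^{0,\lambda}=u$ by Theorem \ref{theo:unique}.
\end{proof}

\section{Global in time existence for helical initial data}\label{sec:global}

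\subsection{Short times and preservation of the symmetry}

\begin{lem}\label{lem:helical}
Let $f$ be helical and divergence free.
\begin{enumerate}
\item $\norm{f}_\VV\le[f]_1\lesssim\norm{f}_\VV$.
\item If $f$ is $C^1$, then $\sigma(f,t)\lesssim t\norm{f}_{L^\infty}+t^{3/2}\norm{\na f}_{L^\infty}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The measure $m=|\curl f|$ is invariant under every $S_\theta$. The orbit $\theta\mapsto S_\theta x$ has curvature at most $1/2$. For $l\le1$, its arc of length one from $x$ therefore contains at least $c/l$ points at mutual distance $2l$ or more. The balls of radius $l$ centered at them are disjoint, lie in $B(x,2)$, and have equal mass. So $m(B(x,l))\lesssim l\,m(B(x,2))$, and Lemma \ref{lem:morrey}(a) gives the second inequality. The first one is clear.

(b) Let $\xi=(-x_2,x_1,1)$. Differentiating the symmetry gives $\xi\cdot\na f=e_3\times f$. Since $|\xi|\ge1$, the unit field $\vect=\xi/|\xi|$ is $1$-Lipschitz. Hence
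\[
|\vect(x)\cdot\na f(y)|\le|f(y)|+|x-y|\,|\na f(y)|,
\]
which implies the claim.
\end{proof}

By \eqref{heat} and \eqref{smooth}, helical data and helical solutions in $X(K,\rho,T)$ thus satisfy
\begin{equation}\label{sigmahel}
\sigma(e^{t\Delta}u_0,t)\lesssim t^{1/2}\norm{u_0}_\VV\quad(t\le1),\qquad \sigma(u(t),t)\le C(K)\,t^{1/2}.
\end{equation}

\begin{prop}\label{prop:short}
For every $M$ there are $K_M$ and $T_M\in(0,1]$ such that each helical divergence-free $u_0$ with $\norm{u_0}_\VV\le M$ is the datum of a helical solution in $X(K_M,1,T_M)$. For smooth data this is the classical solution.
\end{prop}

\begin{proof}
By Lemma \ref{lem:helical}(a) and \eqref{sigmahel}, Theorem \ref{theo:local} applies with some $\rho\le1$ that depends only on $M$. The field $R_\theta^{-1}u(t,S_\theta x)$ is a solution with the same datum and the same bounds. By Theorem \ref{theo:unique} it equals $u$, so $u$ is helical. A covering argument gives $[f]_1\le C(\rho)[f]_\rho$, so we can replace $\rho$ by $1$ after enlarging $K$. For smooth data, Proposition \ref{prop:apriori} shows that the classical solution obeys the same bounds.
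\end{proof}

\subsection{Energy estimates without decay}

We write $\bar f$ for the average of $f$ in $x_3$, and $f^\circ=f-\bar f$. If $u$ is smooth, helical and divergence free, then $\bar u$ is divergence free, independent of $x_3$, and equivariant under all $R_\theta$. Its radial component therefore vanishes:
\begin{equation}\label{mean}
\bar u=\bar u_\theta(r)\,e_\theta+\bar u_3(r)\,e_3 .
\end{equation}
The weighted estimate below is in the spirit of the work of Gallay and Slijep\v{c}evi\'c \cite{GSl} on two-dimensional flows in a cylinder. The passage from energy dissipation to an $L^1$ bound on the vorticity goes back to Constantin \cite{Con}.

\begin{prop}\label{prop:energy}
Let $u$ be a helical classical solution on $[0,T^*)$, with $\norm{u_0}_{W^{1,\infty}}\le M$ and $M\ge1$. For every $T<\infty$, we have $\norm{u(t)}_\VV\le C(M,T)$ whenever $t<\min(T,T^*)$.
\end{prop}

\begin{proof}
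Integrals are over $\RRT$ unless stated otherwise.

\emph{Step 1: weights.} Let $L$ be large and $r_L=(L^2+r^2)^{1/2}$. For $a\ge L$ define
\[
\phi_a=\frac1{r_L}\sech\Big(\frac{r_L-a}{L}\Big),\qquad \psi_a=\frac{(L+r^2)^{1/2}}{L\,r_L}\,\phi_a^{1/2}.
\]
We have $r\,dr=r_L\,dr_L$, $|\na r_L|=r/r_L$ and $|\na^2r_L|\lesssim1/L$. It follows that, uniformly in $a$,
\begin{equation}\label{weights}
\begin{gathered}
\int\phi_a\le4\pi^3L,\qquad |\na\phi_a|\le\frac{2r}{L\,r_L}\phi_a\le2\psi_a\phi_a^{1/2},\\
|\Delta\phi_a|\lesssim L^{-2}\phi_a,\qquad |\na\psi_a|+|\na^2\psi_a|\lesssim L^{-1/2}\psi_a.
\end{gathered}
\end{equation}
Set
\[
E_a=\int\phi_a|u|^2,\qquad D_a=\int\phi_a|\na u|^2,\qquad \EE=\sup_{a\ge L}E_a.
\]
The function $\EE$ is continuous on $[0,T^*)$.

On the shell $\mathcal A_j=\{j\le r<j+1\}$, the weights are comparable to their values at $r=j$. With $a_j=(L^2+j^2)^{1/2}$, this gives $\int_{\mathcal A_j}|u|^2\lesssim a_jE_{a_j}\le a_j\EE$. By Lemma \ref{lem:lady},
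\[
\int_{\mathcal A_j}\psi_a^2|u|^4\lesssim\frac{L+j^2}{L^2a_j^2}\,\frac{a_j\EE}{j+1}\int_{\mathcal A_j}\phi_a(|u|^2+|\na u|^2).
\]
Since $L+j^2\le2a_j(j+1)$, summing over $j\ge0$ yields
\begin{equation}\label{L4}
\int\psi_a^2|u|^4\lesssim L^{-2}\EE\,(E_a+D_a).
\end{equation}

\emph{Step 2: pressure.} The gradient of $p$ is bounded and periodic. Hence $p(\cdot+2\pi e_3)-p$ is constant in space, and this constant is zero because $p\in BMO$. So $p$ is periodic, $p^\circ$ is bounded, and $\bar p$ grows at most linearly. By \eqref{mean},
\[
\int\bar p\,u\cdot\na\phi_a=\int\bar p\,\bar u\cdot\na\phi_a=0.
\]
Moreover $-\Delta p^\circ=\sum_{i,j}\pa_i\pa_j(u_iu_j)^\circ$. For large $L$, Lemma \ref{lem:pressure} and \eqref{weights} give
\[
\norm{\psi_ap^\circ}_{L^2}\lesssim\norm{\psi_a|u|^2}_{L^2}.
\]

\emph{Step 3: energy.} Multiply \eqref{NS} by $\phi_au$ and integrate. By Step 2, \eqref{weights} and \eqref{L4},
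\[
\begin{aligned}
E_a'+2D_a&=\int|u|^2\Delta\phi_a+\int(|u|^2+2p^\circ)\,u\cdot\na\phi_a\\
&\lesssim L^{-2}E_a+L^{-1}E_a^{1/2}\EE^{1/2}(E_a+D_a)^{1/2}.
\end{aligned}
\]
Young's inequality gives
\[
E_a'+D_a\lesssim L^{-2}\EE+L^{-1}\EE^{3/2}+L^{-2}\EE^2.
\]
Let $\Lambda=4\pi^3M^2$, so that $\EE(0)\le\Lambda L$. As long as $\EE\le2\Lambda L$, we have $E_a'+D_a\le C(M)L^{1/2}$. Fix $L=L(M,T)$ so large that $C(M)TL^{1/2}\le\Lambda L/2$. By continuity,
\begin{equation}\label{energy}
E_a(t)+\int_0^tD_a\le\tfrac32\Lambda L\qquad\text{for all }a\ge L,\ t<\min(T,T^*).
\end{equation}

\emph{Step 4: vorticity.} The function $h=(1+|\w|^2)^{1/2}$ satisfies
\[
\pa_th+u\cdot\na h-\Delta h\le|\w||\na u|.
\]
Therefore
\[
\frac d{dt}\int\phi_ah\lesssim\int\phi_a\big((1+|u|)h+|\na u|^2\big)\lesssim L+E_a+D_a,
\]
and \eqref{energy} gives $\int\phi_a|\w(t)|\le C(M,T)$.

Finally, let $g\ge0$ be helical and $x\in\RR^3$. The shell $\{|r-|\widetilde x||<1\}\subset\RRT$ contains at least $c(1+|\widetilde x|)$ disjoint balls of the form $S_\theta B(x,1)$. With $a=r_L(x)$ we have $\phi_a\gtrsim1/a$ on this shell, so
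\[
\int_{B(x,1)}g\lesssim\frac a{1+|\widetilde x|}\int\phi_ag\le L\int\phi_ag.
\]
Taking $g=|u|^2$ and $g=|\w|$ completes the proof.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{theo:main}]
(a) Take the solution of Proposition \ref{prop:short} and let $t_0=T_M/2$. By \eqref{smooth}, $u(t_0)$ is a smooth datum whose $W^{1,\infty}$ norm is bounded in terms of $M$. Continue $u$ as a classical solution up to its maximal time $T^*$. It remains helical by Lemma \ref{lem:bounded}.

Fix $T<\infty$. Proposition \ref{prop:energy} gives $\norm{u(t)}_\VV\le M'=M'(M,T)$ for $t_0\le t<\min(T,T^*)$. By Proposition \ref{prop:short}, the solution extends from each such $t$ for a time $T_{M'}$. Hence $T^*\ge T$, and so $T^*=\infty$. For $2t_0\le t\le T$, we restart at time $t-\tau$ with $\tau=\min(T_{M'},t_0)$ and get $\norm{u(t)}_{L^\infty}\le K_{M'}\tau^{-1/2}$.

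(b) Each $v(t_n)$ is a smooth datum, and $v(t_n+\cdot)$ is its classical solution. By Proposition \ref{prop:short}, for large $n$ these solutions lie in a class $X(K,1,T')$ that does not depend on $n$. Lemma \ref{lem:compact}(b) shows that $v$ lies in the same class and has datum $u_0$. Enlarge $K$ and decrease $T'$ so that the class also contains $u$. By \eqref{sigmahel} and Theorem \ref{theo:unique}, $u=v$ for small times. Lemma \ref{lem:bounded} gives equality for later times.

(c) Fix $T\ge1$. By (a), Lemma \ref{lem:helical}(a) and a covering argument, the solutions lie in a fixed class $X(K,\sqrt T,T)$. By Lemma \ref{lem:compact}(b), every subsequence has a limit point, which is helical and has datum $u_0$. It equals $u$ by (b).
\end{proof}

\subsection{Finite measures}

\begin{proof}[Proof of Theorem \ref{theo:finite}]
Lebesgue norms are taken on $\RRT$.

\emph{Existence.} If $\mu$ is a finite helical measure, the $x_3$-marginal of $|\mu|$ is uniform. Enclosing a ball in a horizontal slab, we get $\norm{\mu}_{\MM_\infty}\le\pi^{-1}|\mu|(\RRT)$. By Lemma \ref{lem:morrey}(c),
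\begin{equation}\label{BSV}
\norm{\BS[\mu]}_\VV\lesssim|\mu|(\RRT).
\end{equation}
Let $u$ be the solution of Theorem \ref{theo:main} with $u_0=\BS[\w_0]$. Its vorticity is bounded in $L^1$ for small times by Theorem \ref{theo:local}(b). For later times $u$ is bounded, so Duhamel's formula for \eqref{NSw} gives $\w\in C((0,\infty);L^1\cap L^\infty)$. Also $\w(t)\rightharpoonup\w_0$, and $\int\w(t)$ is conserved because $\norm{u\times\w}_{L^1}\lesssim t^{-1/2}$ near $t=0$.

For $s\ge1$, estimate \eqref{cover} gives
\[
\norm{e^{s\Delta}\BB[u,u](t)}_{L^\infty}\lesssim s^{-1/2}\int_0^t\norm{|u|^2}_\uloc\,d\tau.
\]
Hence $e^{s\Delta}u(t)\to0$ uniformly as $s\to\infty$, and $u(t)=\BS[\w(t)]$ by \eqref{ident}.

\emph{Uniqueness.} Let $\w'$ be another solution in the stated class, and $u'=\BS[\w']$. Then $u'$ is bounded on compact time intervals. The two sides of \eqref{mild} for $u'$ are divergence free and have the same curl, and their heat flows tend to zero at infinite time. By \eqref{ident} they are equal, so $u'$ is a regular solution. It is bounded in $\VV$ by \eqref{BSV}. Dominated convergence in the integral defining $\BS$ shows that $u'(t)\to u_0$ in distributions. Theorem \ref{theo:main}(b) gives $u'=u$.

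\emph{Large times.} We separate the vertical mean from the oscillation, as in \cite{GR,Vila}. Constants may now depend on $u$. The heat kernel of $\RRT$ is the product of those of $\RR^2$ and $\TT$, so
\begin{equation}\label{gap}
\norm{\na^je^{t\Delta}f^\circ}_{L^q}\lesssim t^{-j/2}e^{-t/2}\norm{f^\circ}_{L^q},\qquad j=0,1,\quad 1\le q\le\infty.
\end{equation}
In particular $\norm{u^\circ}_{L^q}\lesssim\norm{\w^\circ}_{L^q}$.

If $f,g$ have the form \eqref{mean}, then $f\cdot\na g=-r^{-1}f_\theta g_\theta\,e_r$. This field is a gradient, and it is pointwise orthogonal to all fields of that form. Let $H(t)=e^{(t-1)\Delta}\bar u(1)$ for $t\ge1$. Since $\bar\w(1)\in L^{4/3}$, we have $\bar u(1)\in L^4$. Thus $H$ is a regular solution of the form \eqref{mean}, and $\norm{H(t)}_{W^{1,\infty}}\to0$.

The difference $v=u-H$ solves a linear Stokes system with bounded coefficients, and $v(1)=u^\circ(1)\in L^2$. So $v$ has finite energy. By the orthogonality above and Poincar\'e's inequality in $x_3$,
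\[
\begin{aligned}
\frac12\frac d{dt}\norm{v}_{L^2}^2+\norm{\na v}_{L^2}^2&=-\int(v\cdot\na H)\cdot v=-\int(v^\circ\cdot\na H)\cdot v^\circ\\
&\le\norm{\na H}_{L^\infty}\norm{\na v}_{L^2}^2.
\end{aligned}
\]
Hence $\norm{v}_{L^2}$ is bounded and $\int_1^\infty\norm{\na v}_{L^2}^2dt<\infty$. Choose $t_n\in[n,n+1]$ with $\norm{\na v(t_n)}_{L^2}\to0$. Ladyzhenskaya's inequality on horizontal planes and the symmetry give $\norm{v}_{L^4}^2\lesssim\norm{v}_{L^2}\norm{\na v}_{L^2}$. Therefore $\norm{u(t_n)}_\VV\to0$.

The intervals $[t_n+1,t_n+3]$ cover a half-line. By Theorem \ref{theo:main} and \eqref{smooth}, $\na u$ is uniformly bounded on them. Interpolation then gives $\norm{u(t_n)}_{L^\infty}\to0$, and Lemma \ref{lem:bounded} gives $\norm{u(t)}_{W^{1,\infty}}\to0$.

Now $(u\times\w)^\circ=\bar u\times\w^\circ+(u^\circ\times\w)^\circ$, so
\[
\norm{(u\times\w)^\circ}_{L^1}\lesssim\norm{u}_{W^{1,\infty}}\norm{\w^\circ}_{L^1}.
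\]
We write Duhamel's formula for $\w^\circ$ from a large time, use \eqref{gap}, and absorb the integral term. This gives $\norm{\w^\circ(t)}_{L^1}\lesssim e^{-t/4}$. Since $\curl(\bar u\times\bar\w)=0$,
\[
\bar\w(t)=e^{(t-1)\Delta}\bar\w(1)+\int_1^t\curl e^{(t-s)\Delta}\,\overline{u^\circ\times\w^\circ}\,ds .
\]
The integral is $O(t^{-1/2})$ in $L^1$. By rotation invariance and conservation of $\int\w$, we have $\int_{\RR^2}\bar\w(1)=\alpha e_3$. So the first term differs from $\alpha t^{-1}G(\widetilde x/\sqrt t)e_3$ by $o(1)$ in $L^1$. This proves the convergence, and with it the uniform $L^1$ bound.
\end{proof}

\appendix
\section{Appendix}

\subsection{Morrey spaces}

\begin{lem}\label{lem:morrey}
Let $f$ be divergence free with $\norm{f}_\uloc<\infty$, let $\mu=\curl f$, and let $0<\rho<\infty$.
\begin{enumerate}
\item $[f]_\rho\lesssim\rho\norm{e^{\rho^2\Delta}f}_{L^\infty}+\norm{\mu}_{\MM_\rho}$.
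\item A set of such fields on which $[\cdot]_\rho$ is bounded is relatively compact in $L^1_\loc$.
\item If $[f]_\infty<\infty$, then $f=\BS[\mu]$. Conversely, for any divergence-free measure $\mu$ with $\norm{\mu}_{\MM_\infty}<\infty$, the field $\BS[\mu]$ has curl $\mu$, and $[\BS[\mu]]_\infty\lesssim\norm{\mu}_{\MM_\infty}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $-\Delta f=\curl\mu$,
\begin{equation}\label{ident}
f-e^{\tau\Delta}f=\int_0^\tau\curl e^{s\Delta}\mu\,ds.
\end{equation}
For $l,\sqrt s\le\rho$, Minkowski's inequality and \eqref{cover} give
\[
\int_{B(x,l)}|\curl e^{s\Delta}\mu|\lesssim\min\big(ls^{-1/2},\,l^3s^{-3/2}\big)\norm{\mu}_{\MM_\rho}.
\]
The integral of the minimum over $s\in(0,\infty)$ is $4l^2$. Taking $\tau=\rho^2$ proves (a).

The same bound gives $\int_{B(x,\rho)}|f-e^{\tau\Delta}f|\lesssim\tau^{1/2}\rho\,[f]_\rho$. Together with \eqref{heat} and the Arzel\`a--Ascoli theorem, this proves (b).

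For the first part of (c), let $\tau\to\infty$ and use \eqref{heat}. For the converse, the bound above shows that the integral converges and has the stated size. Its curl is $-\int_0^\infty\Delta e^{s\Delta}\mu\,ds=\mu$.
\end{proof}

\subsection{Analysis in \texorpdfstring{$\RRT$}{R2 x T}}

The next lemma is a version on shells of the helical Ladyzhenskaya inequality of \cite{MTL}. A version on cylinders appears in \cite{GH1}.

\begin{lem}\label{lem:lady}
Let $u$ be smooth and helical, and $\mathcal A_j=\{j\le r<j+1\}\subset\RRT$ for an integer $j\ge0$. Then
\[
\int_{\mathcal A_j}|u|^4\lesssim\frac1{j+1}\int_{\mathcal A_j}|u|^2\int_{\mathcal A_j}(|u|^2+|\na u|^2).
\]
\end{lem}

\begin{proof}
The scalars $|u|$ and $|\na u|$ are helical. If $j=0$, their powers have the same integral over every horizontal section of $\mathcal A_0$, and we apply the two-dimensional Ladyzhenskaya inequality on the unit disc.

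If $j\ge1$, the integral of a nonnegative helical scalar over $\mathcal A_j$ is comparable to $j$ times its integral $dr\,dx_3$ over one meridional section $[j,j+1]\times\TT$. We apply the two-dimensional inequality to $|u|$ on that section. The powers of $j$ combine to $j\cdot j^{-2}$.
\end{proof}

\begin{lem}\label{lem:pressure}
There is $c>0$ with the following property. Let $\psi\in L^2(\RRT)$ be smooth, positive and independent of $x_3$, with $|\na\psi|+|\na^2\psi|\le c\psi$. If $q$ and $F$ are bounded on $\RRT$, $\bar q=0$, and $-\Delta q=\sum_{i,j}\pa_i\pa_jF_{ij}^\circ$, then
\[
\norm{\psi q}_{L^2}\lesssim\norm{\psi F}_{L^2}.
\]
\end{lem}

\begin{proof}
The function $\psi q\in L^2$ has zero mean in $x_3$. By the Fourier transform, there is $\varphi$ with $-\Delta\varphi=\psi q$ and $\norm{\varphi}_{H^2}\lesssim\norm{\psi q}_{L^2}$. Testing the equation with $\psi\varphi\in W^{2,1}$, we get
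\[
\begin{aligned}
\norm{\psi q}_{L^2}^2&=\int q\,(2\na\psi\cdot\na\varphi+\varphi\Delta\psi)+\sum_{i,j}\int F_{ij}^\circ\,\pa_i\pa_j(\psi\varphi)\\
&\lesssim c\norm{\psi q}_{L^2}^2+\norm{\psi F}_{L^2}\norm{\psi q}_{L^2}.
\end{aligned}
\]
For small $c$, the first term on the right is absorbed.
\end{proof}

\end{document}
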